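\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[scale=0.8]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Cl}{\mathcal{C}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{\textbf{Fisher's exponent and the exact sizes of clusters in planar percolation}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We estimate the probability that the cluster of the origin has exactly $n$ sites in planar percolation, for every $n$ and uniformly on both sides of the critical point. Our upper and lower bounds have the form predicted by the scaling hypothesis of Fisher and Stauffer, and they differ only in the constants. For critical site percolation on the triangular lattice, we prove that this probability is regularly varying with index $-96/91$. Thus Fisher's exponent exists and equals $187/91$. The lower bound rests on the exact-size surgery of Cerf and Forien, which we carry out at the scale of the correlation length.
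\end{abstract}

\textbf{Keywords:} percolation, cluster size distribution, critical exponents, local limit theorem

\medskip
\textbf{Mathematics Subject Classification (2020):} 60K35, 82B43, 82B27

\section{Introduction}

The scaling theory of percolation starts from a prediction for the number of clusters with exactly $n$ sites. In two dimensions, the rigorous theory describes the clusters with at least $n$ sites. The aim of this article is to pass from the second quantity to the first. We begin with our main estimate, which covers a whole neighbourhood of the critical point.

\subsection{The cluster size distribution and the main estimate}

Consider site percolation with parameter $p$ on the triangular lattice, whose critical point is $1/2$. Let $\Cl_0$ be the open cluster of the origin, and let $\pi_1(r)$ be the probability, at $p=1/2$, that $\Cl_0$ reaches distance $r$. We set
$$s(r)\ =\ r^2\pi_1(r)\qquad\text{and}\qquad \ell(n)\ =\ \min\big\{\,r\ge1\ :\ s(r)\ge n\,\big\}\,.$$
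A critical cluster of diameter $r$ has about $s(r)$ sites, and one with $n$ sites has diameter about $\ell(n)$. Let $L=L(p)$ be the characteristic length (see section~\ref{known}) and let $S=s(L)$, with $L=S=\infty$ at $p=1/2$. Finally, put
$$\psi_p(n)\ =\ \frac nS\quad\text{if }p\le\frac12\qquad\text{and}\qquad \psi_p(n)\ =\ \sqrt{\frac nS}\quad\text{if }p>\frac12\,.$$

\begin{theorem}\label{main}
There exist $\delta_0,c,C>0$ such that, for $|p-1/2|\le\delta_0$ and every $n\ge1$,
\begin{equation}\label{twosided}
\frac{c}{\ell(n)^2}\,e^{-C\psi_p(n)}\ \le\ \Pp_p\big(|\Cl_0|=n\big)\ \le\ \frac{C}{\ell(n)^2}\,e^{-c\psi_p(n)}
\end{equation}
and
\begin{equation}\label{lipschitz}
\Big|\,\Pp_p\big(|\Cl_0|=n+1\big)-\Pp_p\big(|\Cl_0|=n\big)\Big|\ \le\ \frac{C}{n\,\ell(n)^2}\,e^{-c\psi_p(n)}\,.
\end{equation}
The same statement holds for bond percolation on the square lattice.
\end{theorem}

In particular, at the critical point, $\Pp_{1/2}(|\Cl_0|=n)$ is of order $\ell(n)^{-2}$ for every $n$, and the ratio of two consecutive terms is $1+O(1/n)$.

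\subsection{An exact equivalent at the critical point}

On the triangular lattice, we have $\pi_1(r)=r^{-5/48+o(1)}$ by \cite{LSW} and $L(p)=|p-1/2|^{-4/3+o(1)}$ by \cite{Kesten87,SW}. Hence
\begin{equation}\label{exponents}
\ell(n)\ =\ n^{48/91+o(1)}\qquad\text{and}\qquad S\ =\ |p-1/2|^{-91/36+o(1)}\,.
\end{equation}
Combining theorem~\ref{main} with the scaling limit of the cluster masses, we obtain more than the exponent.

\begin{theorem}\label{sharp}
For critical site percolation on the triangular lattice, the sequence $\Pp_{1/2}(|\Cl_0|=n)$ is regularly varying with index $-96/91$, and
$$\Pp_{1/2}\big(|\Cl_0|=n\big)\ \stackrel{n\to\infty}{\sim}\ \frac{5}{91\,n}\,\Pp_{1/2}\big(|\Cl_0|\ge n\big)\ =\ n^{-96/91+o(1)}\,.$$
\end{theorem}

\subsection{The scaling hypothesis}

The number per site of clusters of size $n$ is
$$\nu(n)\ =\ \frac1n\,\Pp_p\big(|\Cl_0|=n\big)\,.$$
Following the droplet model of Fisher \cite{Fisher}, Stauffer \cite{Stauffer} postulated that $\nu(n)\approx n^{-\tau}f\big((p-p_c)n^{\sigma}\big)$ near the critical point. The planar values were predicted to be $\tau=187/91$ and $\sigma=36/91$. This hypothesis is the usual starting point of the heuristic derivation of the scaling relations. Likewise, the exponent $\delta$ is classically defined by $\Pp_{p_c}(|\Cl_0|=n)\approx n^{-1-1/\delta}$, see \cite[chapter 9]{Grimmett}.

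Theorem~\ref{sharp} shows that $\tau$ and $\delta$ exist in this pointwise sense, with the predicted values. Theorem~\ref{main} and (\ref{exponents}) establish the scaling form up to constants, with $\sigma=36/91$. By (\ref{twosided}), (\ref{lipschitz}) and the Arzel\`a--Ascoli theorem, every sequence $p\to1/2$, $p\ne1/2$, also has a subsequence along which
$$x\ \longmapsto\ L^2\,\Pp_p\big(|\Cl_0|=\lfloor xS\rfloor\big)$$
converges locally uniformly on $(0,\infty)$ to a positive, locally Lipschitz function. We do not prove that there is only one such scaling function on each side of $1/2$.

\subsection{Earlier results on the sizes of clusters}

\paragraph{Tail estimates.}
Kesten \cite{Kesten86,Kesten87} related the tail and the moments of $|\Cl_0|$ to $\pi_1$ and $L$. With \cite{LSW,SW}, this gives $\Pp_{1/2}(|\Cl_0|\ge n)=n^{-5/91+o(1)}$. Exponential bounds on the sizes of near-critical clusters are due to Nguyen \cite{Nguyen} and to Borgs, Chayes, Kesten and Spencer \cite{BCKS99,BCKS01}. No monotonicity in $n$ is known for $\Pp_{1/2}(|\Cl_0|=n)$, so tail estimates cannot simply be differentiated.

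\paragraph{Clusters of a prescribed size.}
For a fixed $p$, Kunz and Souillard \cite{KS} proved that $\Pp_p(|\Cl_0|=n)$ has an exponential rate, and Madras \cite{Madras} proved that the ratio of consecutive terms converges. Aizenman, Delyon and Souillard \cite{ADS} gave the surface order lower bound for $p>p_c$. These results do not determine the power of $n$ at $p_c$. In high dimensions, Hara and Slade \cite{HS} obtained the pointwise behaviour $n^{-3/2}$ with the lace expansion.

\paragraph{Macroscopic windows.}
The closest planar results are those of van den Berg and Conijn. They showed that the size of the largest critical cluster in a box of side $r$ falls with positive probability in any window $[a\,s(r),b\,s(r)]$ \cite{BC12}, and that the gaps between the largest sizes are of order $s(r)$ \cite{BC13}. Camia, Conijn and Kiss \cite{CCK}, building on Garban, Pete and Schramm \cite{GPS}, constructed the scaling limit of the cluster masses. All these results resolve sizes of order $n$ up to an error $\eps n$. To our knowledge, the pointwise exponent was not known for any planar lattice.

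\paragraph{Our approach.}
In their work on self-organized criticality, Cerf and Forien \cite{CF} have to force a cluster observable to take one exact value. They follow a monotone sequence of configurations and stop just before the observable crosses its target. They then finish by surgery: the cluster is cut into pieces, the pieces are attached again one at a time, and the procedure is repeated inside the last piece. In the plane, this changes $O(\sqrt n)$ edges. That price is of the right order for a fixed $p>p_c$, but it is far too high at $p_c$.

We keep their plan and change the unit of length. Single edges are replaced by Russo--Seymour--Welsh circuits at scale $\ell(n)\wedge L$, so that the surface cost $\sqrt n$ becomes $1+\sqrt{n/S}$. The recursion through smaller and smaller pieces is replaced by a Fourier estimate. This estimate has two sources. We condition on outermost open circuits in a grid of annuli, as in \cite{BC13}. We also adapt the mesh of the grid to the frequency, as Camia, Garban and Newman \cite{CGN} did for the critical Ising magnetization.

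\subsection{Heuristics}

Suppose that a large cluster contains an open circuit of diameter $u$. Resampling the inside of this circuit changes the size of the cluster by an amount of order $s(u)$, and it affects nothing outside. A cluster of diameter $r$ contains at least of order $r/u$ such circuits, for every $u$ between $1$ and $r$. Its size thus receives independent noise at each scale between $1$ and $s(r)$, and its law should be smooth at scale $s(r)$. Since there are about $r^{-2}$ clusters of diameter of order $r$ per site, we expect $\nu(n)$ to be of order $\ell(n)^{-2}n^{-1}$.

\subsection{Outline of the article}

Section~\ref{defs} collects the notation and the known estimates. The smoothness just described is proved in section~\ref{interlude}, and it serves in both halves of theorem~\ref{main}. Section~\ref{upper} combines it with tail estimates to obtain the upper bounds.

Smoothness does not prevent $\nu(n)$ from being very small for some $n$. This is excluded by the surgery of section~\ref{lower}, which ends with the changes needed on the square lattice. Theorem~\ref{sharp} is proved in section~\ref{secsharp}.

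\section{Definitions and notations}\label{defs}

\subsection{The lattice}

We draw the triangular lattice on $\Z^2$, with steps $\pm(1,0)$, $\pm(0,1)$ and $\pm(1,-1)$. Distances and diameters refer to the supremum norm $|\cdot|$. We write $\Lambda_r=[-r,r]^2\cap\Z^2$ and $\partial\Lambda_r=\Lambda_r\setminus\Lambda_{r-1}$. A site $x$ has an \emph{arm} of length $r$ if an open path joins $x$ to $x+\partial\Lambda_r$. We let $\theta=\Pp_p(|\Cl_0|=\infty)$.

The \emph{first site} of a finite cluster is its smallest site in the lexicographic order. By translation invariance, $\nu(n)$ is the probability that a given site is the first site of a cluster of size $n$.

The constants $c,C>0$ may change from line to line and do not depend on $p$ or $n$. The symbol $\asymp$ means equality up to such constants. We always take $p$ so close to $1/2$ that $L$ exceeds a large constant.

\subsection{Known estimates}\label{known}

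For $p\neq1/2$, the length $L(p)$ is the smallest $r$ such that the probability of an open horizontal crossing of $\Lambda_r$ lies outside $[\eps_0,1-\eps_0]$, where $\eps_0$ is a small fixed constant. We use the FKG and BK inequalities and the following facts. For the first three, see \cite{BK,Kesten87,Nolin}. For the fourth, see \cite{Nguyen,BCKS99,BCKS01}.

\begin{itemize}
\item[(P1)] Let $A\ge1$ and $r\le L$. A rectangle with sides between $r/A$ and $Ar$ is crossed in a given direction by an open path with probability at least $c(A)$. The same holds for closed paths.

\item[(P2)] For $r\le r'$ we have $c(r/r')^{1/2}\le\pi_1(r')/\pi_1(r)\le1$, that is,
\begin{equation}\label{growth}
c\,(r'/r)^{3/2}\ \le\ s(r')/s(r)\ \le\ (r'/r)^2\,.
\end{equation}
For fixed $A$ and $r\le AL$, the $\Pp_p$-probability of an arm of length $r$ is of order $\pi_1(r)$. For $p>1/2$, we have $\theta\asymp\pi_1(L)$.

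\item[(P3)] For $p<1/2$, an open path joins $\Lambda_r$ to $\partial\Lambda_{2r}$ with probability at most $Ce^{-cr/L}$. For $p>1/2$, the same holds for closed paths.

\item[(P4)] For $r\le L$, the number $V_r$ of sites of $\Lambda_r$ having an arm of length $r$ satisfies $\E_p\exp\big(cV_r/s(r)\big)\le2$.
\end{itemize}

Note that $n\le s(\ell(n))\le4n$. We shall also use twice the following consequence of the Cauchy--Schwarz inequality: for a random variable $W\ge0$,
\begin{equation}\label{PZ}
\E W\ge cs\ \text{ and }\ \E W^2\le Cs^2\quad\Longrightarrow\quad \Pp\big(c's\le W\le C's\big)\ge c'\,,
\end{equation}
where $c',C'>0$ depend only on $c$ and $C$.

\subsection{Conditioning on circuits}\label{circuits}

Let $\gamma$ be a circuit. We denote by $\xi_\gamma$ the number of sites strictly inside $\gamma$ which are connected to $\gamma$, when the sites of $\gamma$ are declared open and those inside are sampled from $\Pp_p$.

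Consider disjoint boxes, each with an annulus along its boundary. In each annulus, let $\gamma_i$ be the outermost open circuit surrounding the hole, if there is one. Let $\G$ be the $\sigma$-field generated by these circuits and by the states of all the sites which are not strictly inside one of them. We call these sites \emph{revealed}.

Conditionally on $\G$, the insides of the circuits carry independent percolations. An open path which enters and leaves the inside of $\gamma_i$ can be rerouted along $\gamma_i$. Hence the traces of the clusters on the revealed sites are $\G$-measurable, and a cluster $\Cl$ containing a revealed site satisfies
\begin{equation}\label{decomp}
|\Cl|\ =\ \big|\{\text{revealed sites of }\Cl\}\big|+\sum_{i\,:\,\gamma_i\subset\Cl}\xi_{\gamma_i}\,.
\end{equation}
The diameter and the first site of such a cluster are also $\G$-measurable, since the inside of a circuit lies in its convex hull.

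\subsection{Two estimates on masses}

\begin{lemma}\label{mass}
Let $1\le r\le L$.
\begin{itemize}
\item[(i)] If $X\subset r\Z^2$ is finite, the number $T$ of sites of $X+\Lambda_r$ having an arm of length $r$ satisfies $\E_p\exp\big(cT/s(r)\big)\le2^{|X|}$.
\item[(ii)] The number of sites of $\Lambda_{2r}$ connected to $\partial\Lambda_r$ has $L^2$ norm at most $Cs(r)$.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), split $X$ into its $25$ classes modulo $5r\Z^2$. Within a class, the contributions of the boxes are independent. We conclude with (P4) and H\"older's inequality.

For (ii), the sites at a distance in $[2^j,2^{j+1})$ from $\partial\Lambda_r$ are covered by $Cr2^{-j}$ translates of $\Lambda_{2^j}$. Those which are counted have an arm of length $2^j$. By (P4) and (\ref{growth}), the norm is at most $Cr+C\sum_{2^j\le r}r2^{-j}s(2^j)\le Cs(r)$.
\end{proof}

Suppose now that $p>1/2$. For $k\ge2L$, let $\mathcal H_k$ be the event that some site $y$ with $|y|\ge k$ is joined by a closed path to $y+\partial\Lambda_{\lfloor|y|/2\rfloor}$. This event does not depend on the sites of $\Lambda_{L-1}$. Applying (P3) in dyadic annuli, we get
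\begin{equation}\label{Hk}
\Pp_p(\mathcal H_k)\ \le\ Ce^{-ck/L}\,.
\end{equation}
If a finite cluster meets $\Lambda_L$ and $\partial\Lambda_k$, then a closed circuit surrounds it, and $\mathcal H_k$ occurs.

\begin{lemma}\label{bigroom}
Let $p>1/2$ and $r\ge L$. Let $Y^\infty\le Y^\partial$ be the numbers of sites of $\Lambda_r$ connected respectively to infinity and to $\partial\Lambda_r$. There is a constant $C_0$ such that, with probability at least $3/4$, both numbers are within $C_0Sr/L$ of $\theta|\Lambda_r|$.
\end{lemma}

\begin{proof}
Let $a(k)$ be the probability of an arm of length $k$, and let $e(k)=a(k)-\theta$. By (P2), we have $e(k)\le a(k)\le C\pi_1(k\wedge L)$. For $k\ge2L$, the event $\mathcal H_k$ is independent of the existence of an arm of length $\lfloor L/2\rfloor$ at the origin, so that $e(k)\le C\pi_1(L)e^{-ck/L}$. Therefore
$$\E_p\big[Y^\partial-Y^\infty\big]\ \le\ Cr\sum_{k\ge0}e(k)\ \le\ CrL\pi_1(L)\ =\ CSr/L\,.$$
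If $|x|>2k$, the arms of length $k$ at $0$ and at $x$ are independent. The covariance of $\{0\leftrightarrow\infty\}$ and $\{x\leftrightarrow\infty\}$ is then at most $a(k)^2-\theta^2\le2a(k)e(k)$. Hence
$$\operatorname{Var}Y^\infty\ \le\ Cr^2\sum_{k\ge0}(k+1)\,a(k)e(k)\ \le\ Cr^2L^2\pi_1(L)^2\ =\ C(Sr/L)^2\,.$$
The lemma follows from the inequalities of Markov and Chebyshev.
\end{proof}

\section{Fourier interlude}\label{interlude}

\subsection{Main result}

Consider the finite clusters whose first site lies in $[0,r)^2$ and whose diameter is at least $r$. Let $\mathcal N_r$ be their number, and let $\bar\mu_r(n)$ be the expected number of those which have size $n$. We define $\mu_r(n)$ in the same way, keeping only the clusters of diameter less than $2r$. We write $\nabla\mu(n)=\mu(n+1)-\mu(n)$.

\begin{proposition}\label{smooth}
Let $1\le r\le L$. We have $\E_p\,\mathcal N_r^2\le C$. Moreover, let $\mu$ be $\mu_r$, or $\bar\mu_r$, or the law of $\xi_\gamma$ for any circuit $\gamma$ surrounding $\Lambda_r$. Then, for all $n$,
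\begin{equation}\label{differences}
\big|\nabla^k\mu(n)\big|\ \le\ \frac{C}{s(r)^{k+1}}\qquad(k=0,1,2)\,.
\end{equation}
\end{proposition}

Given $u\ge8$, we call \emph{cells} the disjoint boxes $x+\Lambda_{2u}$ with $x\in5u\Z^2$. The \emph{pocket} of a cell is the outermost open circuit in $x+(\Lambda_{2u}\setminus\Lambda_u)$ surrounding $x+\Lambda_u$, if it exists. The ``pocket lemma'' shows that one pocket damps the frequencies of order $1/s(u)$. The ``shoreline lemma'' shows that a long open curve is connected to many pockets.

\subsection{The ``pocket lemma''}

\begin{lemma}[The pocket lemma]\label{pocket}
For each $t$ with $0<|t|\le\pi$, there is an integer $u=u(t)\ge8$, with $s(u)\le C/|t|$, which has the following property. If $u\le L$, then every circuit $\gamma$ in $\Lambda_{2u}\setminus\Lambda_u$ surrounding $\Lambda_u$ satisfies $\big|\E_p\,e^{it\xi_\gamma}\big|\le e^{-c}$.
\end{lemma}

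\begin{proof}
Let $8\le u\le L$ and $\xi=\xi_\gamma$. Let $\mathcal O$ be the $\sigma$-field of the sites outside $\Lambda_u$. We use a prime for the quantities obtained after resampling the sites of $\Lambda_u$.

Set $v=\lfloor u/2\rfloor$, and let $F$ be the indicator of the event that an open path joins $\Lambda_v$ to $\partial\Lambda_u$. It is independent of $\mathcal O$, and $\Pp_p(F=0)\ge c$ by (P1). Let $\xi_{\rm in}$ be the contribution of the sites of $\Lambda_v$ to $\xi$. A site of $\Lambda_v$ with an arm of length $3u$ is connected to $\gamma$, so $\E_p\,\xi_{\rm in}\ge cs(u)$ by (P2). The variables $\xi-\xi_{\rm in}$ and $F$ are increasing, and $\xi_{\rm in}=0$ when $F=0$. The FKG inequality thus gives
$$\frac12\,\E_p\big[(\xi-\xi')(F-F')\big]\ =\ \E_p\operatorname{Cov}(\xi,F\,|\,\mathcal O)\ \ge\ \E_p\operatorname{Cov}(\xi_{\rm in},F\,|\,\mathcal O)\ =\ \Pp_p(F=0)\,\E_p\,\xi_{\rm in}\,.$$
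Hence $\E_p|\xi-\xi'|\ge cs(u)$. On the other hand, a site counted by only one of $\xi$ and $\xi'$ is connected to $\partial\Lambda_u$ in one of the two configurations. Lemma~\ref{mass}(ii) yields $\E_p(\xi-\xi')^2\le Cs(u)^2$. By (\ref{PZ}), there are constants $c_1,C_1$ such that
$$\Pp_p\big(c_1s(u)\le|\xi-\xi'|\le C_1s(u)\big)\ \ge\ c_1\,.$$

Suppose that some $u\ge8$ satisfies $C_1|t|s(u)\le1$, and take the largest one. Then $C_1|t|s(u)\ge1/4$ by (\ref{growth}). If $u\le L$, we obtain
$$\big|\E_p\,e^{it\xi}\big|^2\ \le\ \E_p\Big|\E_p\big[e^{it\xi}\,\big|\,\mathcal O\big]\Big|^2\ =\ \E_p\cos\big(t(\xi-\xi')\big)\ \le\ 1-c\,.$$
Otherwise $|t|$ is bounded below, and we take $u=8$. There are then boundedly many sites inside $\gamma$. So $\xi$ takes each of the values $0$ and $1$ with probability at least $c$, which gives the result.
\end{proof}

\subsection{The ``shoreline lemma''}

\begin{lemma}[The shoreline lemma]\label{shore}
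Let $8\le u\le L$ and let $J$ be an interval of at least $100u$ integers. Let $\gamma$ be a finite connected set of sites, $D$ a set of sites disjoint from $\gamma$, and $h$ an integer, such that:
\begin{itemize}
\item[(a)] every neighbour of $D$ in $J\times\Z$ belongs to $D\cup\gamma$;
\item[(b)] $D$ contains all the sites of $J\times[h,h+10u]$;
\item[(c)] $\gamma$ meets every column of $J\times\Z$ below the height $h$.
\end{itemize}
Declare $\gamma$ open and sample $D$ from $\Pp_p$. Let $N$ be the number of cells contained in $D$ whose pocket exists and is connected to $\gamma$ through $D$. Then, for every $a>0$, we have $\E_p\,e^{-aN}\le e^{-c(a)|J|/u}$.
\end{lemma}

\begin{proof}
Complete the configuration on $D$ to a percolation $\widetilde\omega$ on $\Z^2$, using independent variables outside $D$. Choose $\lfloor|J|/(100u)\rfloor$ disjoint vertical strips of $100u$ columns in $J\times\Z$.

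In one of these strips, let $J'$ index the $10u$ central columns. Let $y=(y_1,y_2)$ be a highest site of $\gamma$ in these columns below the height $h$. By (a) and (b), all the sites of $J'\times(y_2,y_2+10u]$ belong to $D$. This rectangle contains a cell $x+\Lambda_{2u}$, and it is contained in $y+\Lambda_{10u}$. Consider the event that, in $\widetilde\omega$:
\begin{itemize}
\item this cell has a pocket;
\item an open circuit in $y+\Lambda_{20u}$ surrounds $y+\Lambda_{10u}$;
\item an open path joins $x+\Lambda_u$ to $y+\partial\Lambda_{20u}$.
\end{itemize}
It has probability at least $c$, by (P1) and the FKG inequality, and it depends only on the sites of the strip.

On this event, the large circuit meets $\gamma$, because $\gamma$ is connected, contains $y$ and leaves $y+\Lambda_{20u}$. So an $\widetilde\omega$-open path in the strip goes from the pocket to $\gamma$. By (a), its first site outside $D$ lies on $\gamma$. The cell is therefore counted by $N$. Thus $N$ dominates a binomial variable with parameters $\lfloor|J|/(100u)\rfloor$ and $c$.
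\end{proof}

\subsection{Proof of proposition~\ref{smooth}}

\step{Number of clusters:}
We may assume that $r$ is large, since $\mathcal N_r\le r^2$ and (\ref{differences}) is trivial for bounded $r$. Cut the square $[-r,2r]^2$ into vertical rectangles of $\lfloor r/8\rfloor$ columns, discarding the remainder, and likewise into horizontal rectangles. A cluster counted by $\mathcal N_r$ reaches distance $r/2$ from its first site, so it crosses one of these boundedly many rectangles in the short direction. By (P1) and the BK inequality, the maximal number of disjoint open crossings of such a rectangle has a uniformly geometric tail. This proves that $\E_p\,\mathcal N_r^2\le C$.

\step{Reduction to a Fourier bound:}
Put $\widehat\mu(t)=\sum_n\mu(n)e^{itn}$. We claim that
\begin{equation}\label{fourier}
|\widehat\mu(t)|\ \le\ C\exp\Big(-c\sqrt{|t|s(r)}\Big)\qquad\text{for }|t|\le\pi\,.
\end{equation}
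This implies (\ref{differences}), since $|\nabla^k\mu(n)|\le\int_{-\pi}^\pi|t|^k|\widehat\mu(t)|\,dt$. Let $u=u(t)$ be given by lemma~\ref{pocket}. If $u>r/1000$, then $|t|s(r)\le C$, and (\ref{fourier}) holds because $\mu$ has bounded total mass. Assume that $u\le r/1000$. By (\ref{growth}), we have $r/u\ge c\sqrt{|t|s(r)}$. It is thus enough to prove that $|\widehat\mu(t)|\le Ce^{-cr/u}$.

\step{The law of $\xi_\gamma$:}
We condition as in section~\ref{circuits} on the pockets of the cells which lie inside $\gamma$. By (\ref{decomp}) and lemma~\ref{pocket}, we get $|\widehat\mu(t)|\le\E_p\,e^{-cN}$, where $N$ is the number of these pockets connected to $\gamma$. We conclude with lemma~\ref{shore}, taking $J=[-r,r]$, $h=0$, and the inside of $\gamma$ for $D$.

\step{The measures $\mu_r$ and $\bar\mu_r$:}
We condition on the pockets of all the cells. A cluster of diameter at least $r$ contains a revealed site, and whether it is counted by $\mu$ is a $\G$-measurable event. Writing $N(\Cl)$ for the number of pockets contained in $\Cl$, we obtain from (\ref{decomp}) and lemma~\ref{pocket} that
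$$|\widehat\mu(t)|\ \le\ \E_p\sum_{\Cl\text{ counted by }\mathcal N_r}e^{-cN(\Cl)}\,.$$
Take one of the vertical rectangles of the first step. Let $\gamma^1$ be its lowest open left-right crossing, $\gamma^2$ the lowest one strictly above $\gamma^1$, and so on. Every open left-right crossing meets one of these paths.

Given $\gamma^k$, the sites above $\gamma^k$ in the infinite vertical strip containing the rectangle are distributed according to $\Pp_p$. Let $D$ be the set of these sites, and let $h$ be above the rectangle. Lemma~\ref{shore} shows that the clusters crossing this rectangle contribute at most
$$e^{-cr/u}\sum_{k\ge1}\Pp_p(\gamma^k\text{ exists})\ \le\ Ce^{-cr/u}\,.$$
The horizontal rectangles are handled by exchanging the coordinates. \qed

\section{Proof of the upper bounds of theorem~\ref{main}}\label{upper}

We may assume that $n\ge2$, and we write $\psi=\psi_p(n)$. Let $R$ be the largest power of two which does not exceed $\ell(n)\wedge L$. Sorting the clusters by diameter, we have for every size $n'\ge2$
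\begin{equation}\label{classes}
\nu(n')\ =\ \sum_{r=1,2,4,\ldots,R/2}\frac{\mu_r(n')}{r^2}\ +\ \frac{\bar\mu_R(n')}{R^2}\,.
\end{equation}

\subsection{Tail estimates}

The following bounds are obtained by standard arguments, in the spirit of \cite{BCKS99,BCKS01}.

\begin{lemma}\label{tails}
For every $r\le L$, we have $\sum_{n'\ge n}\mu_r(n')\le Ce^{-cn/s(r)}$. Moreover, $\sum_{n'\ge n}\bar\mu_R(n')\le Ce^{-c\psi}$.
\end{lemma}

\begin{proof}
Since $\E_p\,\mathcal N_r^2\le C$, the Cauchy--Schwarz inequality reduces both claims to bounding the probability that one of the counted clusters has at least $n$ sites. A cluster counted by $\mu_r$ lies in $\Lambda_{3r}$, and all its sites have an arm of length $\lceil r/2\rceil$. The first claim thus follows from lemma~\ref{mass}(i).

For the second claim, we may assume that $n>S$, so that $p\ne1/2$ and $R\asymp L$. Tile the plane with squares of side $AR$, one of which is $[0,AR)^2$, where $A$ is a large integer. The squares met by a counted cluster form a $*$-connected set containing this central square. There are at most $C^m$ such sets with $m$ elements.

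\smallskip
\noindent$\bullet$ Let $p<1/2$. If the cluster meets more than nine squares, then each of them is connected to the outside of the $3\times3$ block around it. These events are finite range dependent, and by (P3) they have probability at most $Ce^{-cA}$. For $A$ large, a union bound shows that a counted cluster meets at least $m$ squares with probability at most $Ce^{-m}$.

\smallskip
\noindent$\bullet$ Let $p>1/2$. A counted cluster which meets at least $m$ squares reaches distance $c\sqrt m\,L$, for $m$ large. By (\ref{Hk}), this has probability at most $Ce^{-c\sqrt m}$.

\smallskip
If a counted cluster with at least $n$ sites meets fewer than $m$ squares, then one of the $C^m$ sets of $m$ squares contains $n$ sites with an arm of length $\lceil R/2\rceil$. By lemma~\ref{mass}(i), this has probability at most $C^me^{-cn/S}$. It remains to take $m=\lceil c'n/S\rceil$ with $c'$ small.
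\end{proof}

\subsection{From the tails to the individual sizes}

Let $\mu$ be one of the measures in (\ref{classes}), let $r$ be its scale, and let $b_r$ be the bound given by lemma~\ref{tails} on its tail. Let $n'\ge n$. By (\ref{differences}) with $k=1$, the sequence $\mu$ stays above $\mu(n')/2$ for at least $c\mu(n')s(r)^2$ consecutive sizes starting from $n'$. Hence $c\mu(n')^2s(r)^2\le b_r$, that is,
$$\sup_{n'\ge n}\mu(n')\ \le\ x\ :=\ C\,b_r^{1/2}/s(r)\,.$$
Let $y=C/s(r)^3$ be the bound on $\nabla^2\mu$. We have $|\nabla\mu(n)|\le x$, and $|\nabla\mu(n)|\le x/j+jy$ for every integer $j\ge1$. It follows that
$$|\nabla\mu(n)|\ \le\ 3\sqrt{xy}\ \le\ C\,b_r^{1/4}/s(r)^2\,.$$
By (\ref{growth}), we have $n/s(r)\ge c$ and $(\ell(n)/r)^2\le C(n/s(r))^{4/3}$ for $r\le R$. So (\ref{classes}) gives, for $k=0,1$,
$$\big|\nabla^k\nu(n)\big|\ \le\ \frac{C}{\ell(n)^2\,n^{k+1}}\sum_{r=1,2,4,\ldots,R}\Big(\frac n{s(r)}\Big)^4\,b_r^{1/4}\,.$$
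For $r<R$, we have $b_r=Ce^{-cn/s(r)}$, with $n/s(r)\ge c(R/r)^{3/2}$ and $n/s(r)\ge c(\psi-1)$. For $r=R$, we have $b_R=Ce^{-c\psi}$ and $n/s(R)\le C(1+\psi^2)$. The sum is therefore at most $Ce^{-c\psi}$. Since $\Pp_p(|\Cl_0|=n)=n\nu(n)$, this proves (\ref{lipschitz}) and the upper bound in (\ref{twosided}).

\section{Proof of the lower bound of theorem~\ref{main}}\label{lower}

\subsection{Steering a sum to an exact value}

\begin{lemma}\label{steer}
Let $w\ge8$ and $a_1,\ldots,a_m$ be integers. Let $\xi_1,\ldots,\xi_m$ be independent integer variables such that $\Pp(\xi_i=a_i+x)\ge\kappa/w$ for $x=0,\ldots,w$. If the integer $n$ satisfies $mw/4\le n-\sum a_i\le3mw/4$, then
$$\Pp\big(\xi_1+\cdots+\xi_m=n\big)\ \ge\ (\kappa/8)^{m}/w\,.$$
\end{lemma}

\begin{proof}
Put $\bar x=(n-\sum a_i)/m$. We choose the values $x_i=\xi_i-a_i$ successively, so that $|x_1+\cdots+x_i-i\bar x|\le w/8$. At each step $i<m$, the admissible values form an interval of length $w/4$. This interval is contained in $[\bar x-w/4,\bar x+w/4]\subset[0,w]$, and it contains at least $w/8$ integers. The last value is forced, and it also lies in $[0,w]$.
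\end{proof}

\subsection{The surgery}

\begin{proposition}\label{surgery}
There exist constants $\eps>0$ and $K,m_0,\rho_*\in\mathbb N$ with the following property. Let $\rho$ be a multiple of $K$ with $\rho_*\le\rho\le L$, let $s=s(\rho)$ and let $m\ge m_0$. Assume one of the following:
\begin{itemize}
\item[(a)] $8\eps ms\le n\le16\eps ms$;
\item[(b)] $p>1/2$, and some integer $\rho_0\in[L,m\rho]$ satisfies
$$8\eps ms\ \le\ n-\theta|\Lambda_{\rho_0}|\ \le\ 16\eps ms\qquad\text{and}\qquad C_0S\rho_0/L\ \le\ \eps ms\,.$$
\end{itemize}
Then $\nu(n)\ge e^{-Cm}/(\rho^2s)$.
\end{proposition}

\noindent\textbf{Sketch of the proof:}
We build a thin open frame around $m$ square rooms and seal it with a closed circuit. The frame carries very little mass. Each room may be left almost empty or be filled with about $s$ sites. With all rooms empty the cluster is too small, and with all rooms full it is too large. As in \cite{CF}, we switch the rooms one by one and stop just before the target is crossed. The remaining error is removed with proposition~\ref{smooth} and lemma~\ref{steer}. In case (b), one more room, much larger than the others, supplies most of the mass, and we pay only for its perimeter.

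\begin{proof}
Set $\lambda=\rho/K$. We shall choose $\eps$, then $K$, then $\rho_*$ and $m_0$. The constants $c_j,C_j$ with $j=2,3,4$ do not depend on these choices.

\step{Construction of the frame:}
Let $Q_1,\ldots,Q_m$ be translates of $\Lambda_\rho$. In case (b), add a translate $Q_0$ of $\Lambda_{\rho_0}$. We place these rooms in order, with their centres on the horizontal axis and with distance $3\lambda$ between consecutive rooms. Let $Q$ be their union, and let $\mathcal T$ be the set of the sites within distance $4\lambda$ of the boundary of some room. Since $\rho_0\le m\rho$, the set $\mathcal T$ is covered by at most $C_2mK$ boxes $x+\Lambda_\lambda$ with $x\in\lambda\Z^2$.

Let $\gamma_i$ be the outermost open circuit surrounding $Q_i$ within distance $\lambda$ of $Q_i$. Let $\G$ be the associated $\sigma$-field of section~\ref{circuits}. Consider the $\G$-measurable event
$$\mathcal E\ =\ \left\{\begin{array}{l}\text{all the circuits }\gamma_i\text{ exist and belong to the same cluster }\Cl\,,\\ \text{a closed circuit surrounds }Q\text{ in }\{x:3\lambda<d(x,Q)\le4\lambda\}\end{array}\right\}.$$
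The first condition can be ensured by $O(mK)$ open crossings of rectangles with sides of order $\lambda$, all within distance $2\lambda$ of $Q$. The second can be ensured by $O(mK)$ closed crossings of such rectangles, in a disjoint region. By (P1), the FKG inequality and independence, we get $\Pp_p(\mathcal E)\ge e^{-C_3mK}$, provided that $\lambda$ is large.

\step{The mass of the frame:}
Let $T$ be the number of sites of $\mathcal T$ having an arm of length $\lambda$. By lemma~\ref{mass}(i) and Jensen's inequality,
$$\E_p\exp\big(c\,\E_p[T\,|\,\G]/s(\lambda)\big)\ \le\ 2^{C_2mK}\,.$$
So $\E_p[T\,|\,\G]$ exceeds a large constant multiple of $mKs(\lambda)$ with probability at most $e^{-C_3mK}/2$. By (\ref{growth}), the quantity $Ks(\lambda)$ is at most a constant times $K^{-1/2}s$. Given $\eps$, we can therefore fix $K$ so large that
$$\mathcal E'\ =\ \mathcal E\cap\big\{\E_p[T\,|\,\G]\le\eps ms\big\}\qquad\text{satisfies}\qquad\Pp_p(\mathcal E')\ \ge\ \tfrac12e^{-C_3mK}\,.$$

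From now on we work conditionally on $\G$, on the event $\mathcal E'$. The cluster $\Cl$ is contained in $Q\cup\mathcal T$, and all its sites have an arm of length $\lambda$. By (\ref{decomp}), we have $|\Cl|=M+\sum_i\xi_i$, where $M$ is the number of its revealed sites and the variables $\xi_i=\xi_{\gamma_i}$ are independent. Let $T_i$ be the contribution of the sites of $\mathcal T$ to $\xi_i$, and let $\beta_i=\E_p[T_i\,|\,\G]$. Since $M+\sum T_i\le T$, we have
\begin{equation}\label{thin}
M+\sum_i\beta_i\ \le\ \eps ms\,.
\end{equation}
For $1\le i\le m$, we call the room $Q_i$ \emph{light} if $\beta_i\le s$, and \emph{heavy} otherwise. We shall have $\eps\le1/2$, so the number $m'$ of light rooms is at least $m/2$.

\step{The two states of a room:}
Let $1\le i\le m$. With probability at least $c^K$, a closed circuit runs around $Q_i$, inside $Q_i$ and within distance $\lambda$ of its boundary. In that case $\xi_i=T_i$. The event $\{T_i\le2\beta_i\}$ has probability at least $1/2$, and both events are decreasing. Hence
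\begin{equation}\label{empty}
\Pp_p\big(\xi_i\le2\beta_i\,\big|\,\G\big)\ \ge\ c^K/2\,.
\end{equation}

Let $Y_i$ be the contribution of the sites of $Q_i$ to $\xi_i$, so that $Y_i\le\xi_i\le Y_i+T_i$. A site of $Q_i$ with an arm of length $4\rho$ is connected to $\gamma_i$. So the conditional mean of $Y_i$ is at least $cs$. Its conditional second moment is at most $Cs^2$ by lemma~\ref{mass}(ii). We apply (\ref{PZ}) to $Y_i$ and Markov's inequality to $T_i$. This gives constants $c_4\le1$ and $C_4$ such that every light room satisfies
\begin{equation}\label{full}
\Pp_p\big(c_4s\le\xi_i\le C_4s\,\big|\,\G\big)\ \ge\ c_4\,.
\end{equation}
We now fix $\eps=c_4/64$, and then $K$ as above. The constants below may depend on $K$.

Consider a light room. By (\ref{empty}) and (\ref{full}), there are $\G$-measurable integers
$$a_i^-\in[0,2\beta_i]\qquad\text{and}\qquad a_i^+\in[c_4s,C_4s]$$
at which the conditional law of $\xi_i$ has mass at least $c/s$. By proposition~\ref{smooth}, this law varies by at most $C/s^2$ between consecutive integers. Hence there are constants $\kappa>0$ and $c'\in(0,\eps]$ such that, with $w=\lfloor c's\rfloor$,
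\begin{equation}\label{window}
\Pp_p\big(\xi_i=a_i^\pm+x\,\big|\,\G\big)\ \ge\ \kappa/w\qquad\text{for }x=0,\ldots,w\,.
\end{equation}
We take $\rho_*$ so large that $w\ge8$, and $m_0$ so large that $m_0w/4\ge C_4s$.

\step{The other rooms:}
We require that $\xi_i\le2\beta_i$ in every heavy room. In case (b), we also require that
$$-\eps ms\ \le\ \xi_0-\theta|Q_0|\ \le\ \eps ms+4\beta_0\,.$$
This last event has conditional probability at least $1/2$. Indeed, complete the configuration inside $\gamma_0$ to a percolation on $\Z^2$. The contribution of $Q_0$ to $\xi_0$ then lies between the variables $Y^\infty$ and $Y^\partial$ of lemma~\ref{bigroom}. The rest is at most $T_0$, and $T_0\le4\beta_0$ with probability at least $3/4$.

By (\ref{empty}), all these requirements hold with conditional probability at least $e^{-Cm}$. We condition further on the corresponding values $\xi_i$. In order to have $|\Cl|=n$, the light rooms must supply a total $n^*$ which, by (\ref{thin}) and the assumption on $n$, satisfies
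$$3\eps ms\ \le\ n^*\ \le\ 17\eps ms\,.$$

\step{Stopping before the target:}
Relabel the light rooms from $1$ to $m'$ and set, for $0\le j\le m'$,
$$A_j\ =\ \sum_{i\le j}a_i^++\sum_{i>j}a_i^-+\frac{m'w}{4}\,.$$
By (\ref{thin}), we have $A_0\le2\eps ms+\eps ms/4\le n^*$. At the other end, $A_{m'}\ge c_4sm/2=32\eps ms>n^*$. Let $j$ be the first index such that $A_{j+1}>n^*$. Then
$$A_j\ \le\ n^*\ <\ A_j+C_4s\ \le\ A_j+m'w/2\,.$$
In view of (\ref{window}), we may apply lemma~\ref{steer} with $a_i=a_i^+$ for $i\le j$ and $a_i=a_i^-$ for $i>j$. The light rooms thus supply exactly $n^*$ sites with conditional probability at least $e^{-Cm}/s$.

\step{Conclusion:}
Multiplying the above bounds, we find that $Q\cup\mathcal T$ contains a cluster of size exactly $n$ with probability at least $e^{-Cm}/s$. This probability is at most $|Q\cup\mathcal T|\,\nu(n)\le Cm^2\rho^2\nu(n)$, and the proposition follows.
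\end{proof}

\subsection{Choice of the parameters}

We take $\delta_0$ so small that $L\ge\rho_*+K$. We may assume that $n$ is large, since the lower bound is clear for bounded $n$.

Let first $\rho$ be the largest multiple of $K$ such that $\rho\le L$ and $8\eps m_0s(\rho)\le n$, and let $m=\lfloor n/(8\eps s(\rho))\rfloor$. Then $\rho\ge\rho_*$, $m\ge m_0$, and condition (a) holds. By maximality of $\rho$ and (\ref{growth}), we have $s(\rho)\ge c(n\wedge S)$, whence $m\le C(1+n/S)$. Also $s(\rho)\le Cn$, so $\rho\le C\ell(n)$. Proposition~\ref{surgery} gives
\begin{equation}\label{final}
\Pp_p\big(|\Cl_0|=n\big)\ =\ n\,\nu(n)\ \ge\ \frac{c}{\ell(n)^2}\,e^{-Cm}\,.
\end{equation}
This is the required bound when $p\le1/2$. It is also the required bound when $p>1/2$ and $\psi=\sqrt{n/S}$ is below any fixed constant.

Suppose now that $p>1/2$ and that $\psi$ is large. Let $\rho$ be the largest multiple of $K$ which does not exceed $L$, so that $s=s(\rho)\asymp S$. Let $m=\lceil A\psi\rceil$, where $A$ is a large constant. For $\psi$ large in terms of $A$, we have $16\eps ms\le n/2$. Let $\rho_0$ be the largest integer such that $\theta|\Lambda_{\rho_0}|\le n-8\eps ms$. Since $\theta\asymp S/L^2$, we have $\rho_0\asymp\psi L$, with constants which do not depend on $A$. For $A$ large, it follows that
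$$\rho_0\le m\rho\,,\qquad C_0S\rho_0/L\le\eps ms\qquad\text{and}\qquad\theta\big(|\Lambda_{\rho_0+1}|-|\Lambda_{\rho_0}|\big)\le8\eps ms\,.$$
For $\psi$ large, we also have $\rho_0\ge L$ and $m\ge m_0$. Condition (b) therefore holds, and we obtain (\ref{final}) with $m\le C\psi$. This completes the proof of theorem~\ref{main} on the triangular lattice.

\subsection{The case of the square lattice}

For bond percolation on $\Z^2$, the facts (P1)--(P4) hold with closed paths replaced by dual open paths. Three definitions have to be adjusted:
\begin{itemize}
\item In section~\ref{circuits}, the unrevealed edges are those lying inside a circuit, including the ones which touch it.
\item In lemma~\ref{pocket}, one resamples the edges with both endpoints in $\Lambda_u$.
\item In lemma~\ref{shore}, one samples the edges of the strip which have an endpoint in $D$.
\end{itemize}
The size of a cluster is still its number of sites. The variable $\xi_\gamma$ equals $0$ when all the inner edges are closed. It equals $1$ when the only open one joins $\gamma$ to an inner site. With these conventions, sections~\ref{interlude} to~\ref{lower} apply without further change.

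\section{Proof of theorem~\ref{sharp}}\label{secsharp}

Here $p=1/2$ and the lattice is the triangular one. We embed it with equilateral faces, which distorts distances by a bounded factor. Let $D_R$ be the set of the sites in the Euclidean square $[-R,R]^2$. Let $\widetilde\pi(R)$ be the probability of an open arm from the unit square to the boundary of $D_R$, and put $\widetilde s(R)=R^2\widetilde\pi(R)\asymp s(R)$. We use the following theorem of Camia, Conijn and Kiss \cite{CCK}.

\begin{itemize}
\item[(P5)] Fix $k>\delta>0$, and consider the clusters contained in $D_{kR}$ which have diameter at least $\delta R$. Rescale their counting measures by $R$ in space and by $\widetilde s(R)$ in mass. As $R\to\infty$, this finite family of measures converges in law. In particular, so does the family of the masses $|\Cl|/\widetilde s(R)$.
\end{itemize}

\step{Weak convergence:}
Let $g$ be continuous with compact support in $(0,\infty)$, and set
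$$G_R\ =\ R^2\sum_n\nu(n)\,g\Big(\frac{n}{\widetilde s(R)}\Big)\ =\ \frac{R^2}{|D_{kR}|}\,\E\sum_{\Cl}g\Big(\frac{|\Cl|}{\widetilde s(R)}\Big)\,,$$
where the last sum runs over the clusters whose first site lies in $D_{kR}$. Let $G_R(k,\delta)$ be the same expression with the sum restricted to the clusters of (P5). The number of these clusters has a bounded second moment, by proposition~\ref{smooth}. Hence $G_R(k,\delta)$ converges as $R\to\infty$. The difference $G_R-G_R(k,\delta)$ comes from three kinds of clusters. In the following bounds, the constants depend on $g$.

\smallskip
\noindent$\bullet$ By lemma~\ref{tails}, those of diameter less than $\delta R$ contribute at most $C\sum(R/r)^2e^{-cs(R)/s(r)}$, the sum being over the powers of two $r\le C\delta R$. By (\ref{growth}), this tends to $0$ with $\delta$, uniformly in $R$.

\smallskip
\noindent$\bullet$ Those of diameter at least $\sqrt k\,R$ contribute at most $C/k$, since $\E\,\mathcal N_r\le C$ for every $r$.

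\smallskip
\noindent$\bullet$ The remaining ones leave $D_{kR}$, so their first site is within $C\sqrt k\,R$ of its boundary. By the upper bound of theorem~\ref{main}, they contribute at most $C/\sqrt k$.

\smallskip
Letting $\delta\to0$ and $k\to\infty$, we conclude that $G_R$ converges as $R\to\infty$.

\step{Pointwise convergence:}
Define $F_R(x)=R^2\,\widetilde s(R)\,\nu\big(\lfloor x\widetilde s(R)\rfloor\big)$. On each compact subset of $(0,\infty)$ and for $R$ large, theorem~\ref{main} shows that $F_R\asymp1$ and
$$|F_R(x)-F_R(y)|\ \le\ C\big(|x-y|+1/\widetilde s(R)\big)\,.$$
Since $\int gF_R-G_R\to0$ for every $g$, the functions $F_R$ have only one subsequential limit. They therefore converge locally uniformly to a positive continuous function $F$.

\step{Conclusion:}
Let $R_n$ be the smallest integer such that $\widetilde s(R_n)\ge n$. As $\widetilde\pi$ is non-increasing, we have $\widetilde s(R+1)\le(1+1/R)^2\,\widetilde s(R)$, whence $\widetilde s(R_n)\sim n$. For every $x>0$, it follows that
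$$\frac{\nu(\lfloor xn\rfloor)}{\nu(n)}\ \longrightarrow\ \frac{F(x)}{F(1)}\ \in\ (0,\infty)\,.$$
Thus $\nu$ is regularly varying \cite[section 1.4]{BGT}, and so is $\Pp_{1/2}(|\Cl_0|=n)=n\nu(n)$. By (\ref{twosided}) and (\ref{exponents}), the index of the latter sequence is $-96/91$. The cluster $\Cl_0$ is almost surely finite, so Karamata's theorem \cite[section 1.5]{BGT} gives
$$\Pp_{1/2}\big(|\Cl_0|\ge n\big)\ \sim\ \frac{91}{5}\,n\,\Pp_{1/2}\big(|\Cl_0|=n\big)\,,$$
which is the announced equivalent. \qed

\begin{thebibliography}{99}\small
\bibitem{ADS} M. Aizenman, F. Delyon, B. Souillard. Lower bounds on the cluster size distribution. \emph{J. Stat. Phys.} 23 (1980).
\bibitem{BC12} J. van den Berg, R. Conijn. On the size of the largest cluster in 2D critical percolation. \emph{Electron. Commun. Probab.} 17 (2012).
\bibitem{BC13} J. van den Berg, R. Conijn. The gaps between the sizes of large clusters in 2D critical percolation. \emph{Electron. Commun. Probab.} 18 (2013).
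\bibitem{BK} J. van den Berg, H. Kesten. Inequalities with applications to percolation and reliability. \emph{J. Appl. Probab.} 22 (1985).
\bibitem{BGT} N. H. Bingham, C. M. Goldie, J. L. Teugels. \emph{Regular Variation}. Cambridge University Press, 1987.
\bibitem{BCKS99} C. Borgs, J. T. Chayes, H. Kesten, J. Spencer. Uniform boundedness of critical crossing probabilities implies hyperscaling. \emph{Random Structures Algorithms} 15 (1999).
\bibitem{BCKS01} C. Borgs, J. T. Chayes, H. Kesten, J. Spencer. The birth of the infinite cluster: finite-size scaling in percolation. \emph{Comm. Math. Phys.} 224 (2001).
\bibitem{CCK} F. Camia, R. Conijn, D. Kiss. Conformal measure ensembles for percolation and the FK-Ising model. In \emph{Sojourns in Probability Theory and Statistical Physics II}, Springer, 2019.
\bibitem{CGN} F. Camia, C. Garban, C. M. Newman. Planar Ising magnetization field II. Properties of the critical and near-critical scaling limits. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 52 (2016).
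\bibitem{CF} R. Cerf, N. Forien. Some toy models of self-organized criticality in percolation. arXiv preprint, 2019.
\bibitem{Fisher} M. E. Fisher. The theory of condensation and the critical point. \emph{Physics} 3 (1967).
\bibitem{GPS} C. Garban, G. Pete, O. Schramm. Pivotal, cluster, and interface measures for critical planar percolation. \emph{J. Amer. Math. Soc.} 26 (2013).
\bibitem{Grimmett} G. Grimmett. \emph{Percolation}, second edition. Springer, 1999.
\bibitem{HS} T. Hara, G. Slade. The scaling limit of the incipient infinite cluster in high-dimensional percolation II. Integrated super-Brownian excursion. \emph{J. Math. Phys.} 41 (2000).
\bibitem{Kesten86} H. Kesten. The incipient infinite cluster in two-dimensional percolation. \emph{Probab. Theory Related Fields} 73 (1986).
\bibitem{Kesten87} H. Kesten. Scaling relations for 2D-percolation. \emph{Comm. Math. Phys.} 109 (1987).
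\bibitem{KS} H. Kunz, B. Souillard. Essential singularity in percolation problems and asymptotic behavior of cluster size distribution. \emph{J. Stat. Phys.} 19 (1978).
\bibitem{LSW} G. F. Lawler, O. Schramm, W. Werner. One-arm exponent for critical 2D percolation. \emph{Electron. J. Probab.} 7 (2002).
\bibitem{Madras} N. Madras. A pattern theorem for lattice clusters. \emph{Ann. Comb.} 3 (1999).
\bibitem{Nguyen} B. G. Nguyen. Typical cluster size for two-dimensional percolation processes. \emph{J. Stat. Phys.} 50 (1988).
\bibitem{Nolin} P. Nolin. Near-critical percolation in two dimensions. \emph{Electron. J. Probab.} 13 (2008).
\bibitem{SW} S. Smirnov, W. Werner. Critical exponents for two-dimensional percolation. \emph{Math. Res. Lett.} 8 (2001).
\bibitem{Stauffer} D. Stauffer. Scaling theory of percolation clusters. \emph{Phys. Rep.} 54 (1979).
\end{thebibliography}

\end{document}
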